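\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\mf}{\mathfrak}
\newcommand{\mc}{\mathcal}
\newcommand{\g}{\mf g}
\newcommand{\tg}{\tilde{\mf g}}
\newcommand{\hg}{\hat{\mf g}}
\newcommand{\ot}{\otimes}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\HH}{\mathit{HH}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}

\begin{document}

\title{On the odd restricted cohomology of a reductive Lie algebra}
\author{Claude}
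\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a connected reductive group over an algebraically closed field $k$ of characteristic $p>0$, with Lie algebra $\g$ and first Frobenius kernel $G_1$. Tange proved that $H^1(G_1,k[\g])$ and $H^1(G_1,k[G])$ vanish under mild hypotheses on $p$. We show that under the same hypotheses the cohomology vanishes in every odd degree. For $k[\g]$ we find the exact condition: the odd cohomology is zero if and only if $p$ is pretty good for $G$. The proof uses a Nakano type vanishing theorem for the cotangent bundle of $G/P$, which we establish in every good characteristic. We also show that the analogous statements for Borel subgroups and for the higher Frobenius kernels are false.
\end{abstract}

\maketitle

\section*{Introduction}
Throughout, $k$ is an algebraically closed field of characteristic $p>0$, and $G$ is a connected reductive $k$-group with Lie algebra $\g$ and Frobenius kernels $G_r$. The groups $H^i(G_1,-)$ are the cohomology groups of $\g$ as a restricted Lie algebra. We study them with coefficients in the coordinate rings $k[\g]$ and $k[G]$, with the adjoint and the conjugation action.

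Tange \cite{T1} proved that $H^1(G_1,k[\g])=0$ under the standard hypotheses (H1)--(H3) recalled in Section~\ref{ss.hyp}. He obtained similar results for $k[G]$, for a Borel subgroup $B$, and for all $G_r$. He also pointed out that the cohomology cannot vanish in all positive degrees, because the trivial module is a direct summand. Our main result is that only even degrees can occur, and that this property characterises Herpel's pretty good primes:
$$H^i(G_1,k[\g])=0\text{ for all odd }i\iff p\text{ is pretty good for }G.$$
The right hand side follows from (H1)--(H3). In particular it holds for $\GL_m$ in every characteristic.

Section~\ref{s.prelim} contains preliminaries on pretty good primes, \'etale slices and Hochschild cochains. In Section~\ref{s.nakano} we prove Theorem~\ref{thm.nakano}, which says that $H^q(T^*(G/P),\Omega^j)=0$ if $p$ is good and $q+j>\dim T^*(G/P)$. In Section~\ref{s.U} we use it to describe $H^\bullet(G_1,U(\g))$ locally over the Harish-Chandra centre (Theorem~\ref{thm.U}). The equivalence above is Theorem~\ref{thm.main} in Section~\ref{s.g}. The odd vanishing for $k[G]$ is Theorem~\ref{thm.G} in Section~\ref{s.G}. In Section~\ref{s.counter} we show that Tange's results for $B$ and for $G_r$, $r\ge2$, do not extend to all odd degrees.

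Some special cases have a long history. Theorem~\ref{thm.main} contains the statement that $H^\bullet(G_1,k)$ is concentrated in even degrees. For $p$ larger than the Coxeter number this is due to Friedlander and Parshall \cite{FP1} and Andersen and Jantzen \cite{AJ}. For smaller primes, Bendel, Nakano, Parshall and Pillen \cite{BNPP} obtained results conditional on geometric assumptions, among them the vanishing of $H^q(T^*(G/P),\mc O)$, $q>0$, for certain $P$. This vanishing is the case $j=\dim T^*(G/P)$ of Theorem~\ref{thm.nakano}. It was known in characteristic zero, see \cite{Br}, for $P=B$ \cite{AJ,KLT}, and for $\GL_m$, see \cite{T3}. In characteristic zero Theorem~\ref{thm.nakano} is an instance of the Nakano vanishing for symplectic resolutions, see \cite{Ka}. For $P=B$, the characteristic zero version of our Proposition~\ref{prop.koszul} was obtained from Saito's theory by Ginzburg \cite{Gi}.

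The proof of the odd vanishing goes as follows. The $G$-module $k[\g]$ is isomorphic to $U(\g)$, and $H^\bullet(G_1,U(\g))$ is the Hochschild cohomology of $U(\g)$ relative to its $p$-centre. Near a given central character we replace $U(\g)$ by the Azumaya algebra of Bezrukavnikov, Mirkovi\'c and Rumynin \cite{BMR1,BMR2}. This turns the Hochschild complex into a Koszul complex of polyvector fields, in the spirit of the work of Bezrukavnikov, Lachowska and Qi on small quantum groups \cite{BL,LQ}. By Theorem~\ref{thm.nakano} and duality, the Koszul complex contributes only to even degrees. Theorem~\ref{thm.nakano} is proved by the method of Deligne and Illusie \cite{DI}, applied to the weights of a contracting action on a transverse slice. A theorem of Petrov \cite{Pe} allows us to do this for small $p$.

\section{Preliminaries}\label{s.prelim}
Our general reference for representations is \cite{Jan}. We write $V^{(r)}$ for the $r$-th Frobenius twist of $V$, and we put $n=\dim\g$.

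\subsection{Hypotheses on $p$}\label{ss.hyp}
Fix a maximal torus $T$ with Lie algebra $\mf t$, character group $X(T)$, cocharacter group $Y(T)$, root system $\Phi$ and Weyl group $W$. Let $B\supseteq T$ be the Borel subgroup of the negative roots, and put $h_\alpha=d\alpha^\vee(1)$.

The prime $p$ is \emph{pretty good} for $G$ if neither $X(T)/\Z\Psi$ nor $Y(T)/\Z\Psi^\vee$ has $p$-torsion, for every subset $\Psi\subseteq\Phi$. This property passes to connected reductive subgroups containing $T$. By \cite[Lem.~2.12(a)]{Her} it holds if and only if $p$ is good and the condition is satisfied for $\Psi=\Phi$.

The standard hypotheses are: (H1) the derived group of $G$ is simply connected; (H2) $p$ is good; (H3) $\g$ has a non-degenerate invariant bilinear form. They pass to Levi subgroups. They imply that $p$ is pretty good, since they make the $h_\alpha$, and also the $d\alpha$, linearly independent for $\alpha$ simple \cite[1.2]{T2}. We will use the following consequences of (H1)--(H3), see \cite[Ch.~2, 7, 8]{Jan2}. Centralisers of elements of $\g$ are smooth. The nilpotent cone $\mc N$ has finitely many orbits and is normal. The algebra $k[\g]^G$ is polynomial, $k[\g]$ is free over it, and the schematic zero fibre of $\g\to\Spec k[\g]^G$ is $\mc N$.

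We call $G$ \emph{basic} if it is a direct product of a torus, of general linear groups, and of simply connected simple groups for which $p$ is very good. A basic group satisfies (H1)--(H3), with a symmetric form. The following reduction is essentially contained in \cite{Her}.

\begin{lemma}\label{lem.basic}
If $p$ is pretty good for $G$, then there are separable isogenies $G\leftarrow G'\to\tilde G$ with $\tilde G$ basic. In particular, $\g\cong\Lie\tilde G$ as restricted Lie algebras.
\end{lemma}
\begin{proof}
Write $G=(G^{\rm sc}\times S)/F$, where $G^{\rm sc}$ is semisimple and simply connected, $S$ is the radical of $G$, and $F$ is a finite central subgroup scheme. Let $F^0$ be its identity component and put $G'=(G^{\rm sc}\times S)/F^0$.

We have $F^0\cap S=1$. Since $Y(T)/\Z\Phi^\vee$ has no $p$-torsion, also $F^0\cap G^{\rm sc}=1$. Since $X(T)/\Z\Phi$ has no $p$-torsion, the centre of $G'$ is smooth, so $F^0$ projects onto the identity component of the centre of $G^{\rm sc}$. As $p$ is good, this component is $\prod_{i=1}^a\mu_{q_i}$, where $\SL_{m_1},\dots,\SL_{m_a}$ are the factors of type $A$ with $p\mid m_i$, and $q_i$ is the $p$-part of $m_i$. So $F^0$ is the graph of an embedding $\prod\mu_{q_i}\to S$.

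Choose $\lambda_1,\dots,\lambda_a\in X(S)$ restricting to the inverses of the coordinate characters of $\prod\mu_{q_i}$. Choose further characters $\lambda_j$, trivial on $\prod\mu_{q_i}$, which complete these to a basis of $X(S)/pX(S)$. The maps $(g_i,s)\mapsto\lambda_i(s)g_i\in\GL_{m_i}$, the other simple factors and the $\lambda_j$ define an isogeny from $G^{\rm sc}\times S$ onto a basic group. The identity component of its kernel is $F^0$.
\end{proof}

\subsection{\'Etale slices}
If $V$ is an affine $G$-variety, then $H^i(G_r,k[V])$ is a finite module over $k[V]^{p^r}$. We regard its support as a closed $G$-stable subset of $V$.

\begin{lemma}\label{lem.slice}
Let $H$ be a smooth closed subgroup of $G$, and let $\psi:V'\to V$ be an $H$-equivariant morphism from an affine $H$-variety to an affine $G$-variety. Assume that $G\times^HV'\to V$ is \'etale at $[1,v]$. Then $v$ lies in the support of $H^i(H_r,k[V'])$ if and only if $\psi(v)$ lies in the support of $H^i(G_r,k[V])$.
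\end{lemma}
\begin{proof}
For any $G$-variety $E$, apply $H^i(G_r,-)$ to the direct image of $\mc O_E$ on $E^{(r)}$, and call the resulting sheaf $\mc H(E)$. If $E'\to E$ is \'etale and equivariant, then $E'=E\times_{E^{(r)}}E'^{(r)}$, so $\mc H(E')$ is the pull-back of $\mc H(E)$. It therefore suffices to find the support of $\mc H(E)$ for $E=G\times^HV'$.

The base change of $E$ along the faithfully flat map $(G\times V')^{(r)}\to E^{(r)}$ is $(G\times V')/H_r$. Since $k[G]$ is injective for $G_r$ and for $H_r$, the pull-back of $\mc H(E)$ is
\begin{align*}
H^i\big(G_r,(k[G]\ot k[V'])^{H_r}\big)&=H^i\big(G_r\times H_r,k[G]\ot k[V']\big)\\
&=k[G^{(r)}]\ot H^i(H_r,k[V']).\qedhere
\end{align*}
\end{proof}

\subsection{Hochschild cochains}
For a $k$-algebra $A$ and an $A$-bimodule $M$, let $(C^\bullet(A,M),\partial)$ be the Hochschild complex and $\HH^\bullet(A,M)$ its cohomology. Put $A^e=A\ot A^{\rm op}$. We say that a central element $z\in A$ acts \emph{symmetrically} on $M$ if $zm=mz$ for all $m\in M$. In that case we put
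$$(\xi_zf)(a_1,\dots,a_{j-1})=\sum_{i=0}^{j-1}(-1)^if(a_1,\dots,a_i,z,a_{i+1},\dots,a_{j-1}).$$
The operators $\xi_z$ have square zero, and they anticommute with each other and with $\partial$. They are the transposes of the shuffle products with $z$ on the bar resolution of $A$. These shuffle products also anticommute and have square zero, and they are homotopies for the elements $z\ot1-1\ot z$ of $A^e$.

\begin{lemma}\label{lem.hkr}
Let $D$ be an Azumaya algebra over a smooth $k$-algebra $C$, and let $M$ be a $D$-bimodule on which $C$ acts symmetrically. Then
$$f\mapsto\big(dc_1\wedge\dots\wedge dc_j\mapsto\xi_{c_j}\cdots\xi_{c_1}f\big)$$
is an isomorphism $\HH^j(D,M)\to\Hom_C(\Omega_C^j,\HH^0(D,M))$. It carries $\xi_c$ to contraction with $dc$.
\end{lemma}
\begin{proof}
For $D=C$ the map is antisymmetrisation, and the assertion is the theorem of Hochschild, Kostant and Rosenberg \cite{HKR}, which holds in any characteristic. In general $D^e$ is flat over $C^e$, so there is a change of rings spectral sequence
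$$\Ext^a_{D\ot_CD^{\rm op}}(D,\HH^b(C,M))\Longrightarrow\HH^{a+b}(D,M).$$
The $D\ot_CD^{\rm op}$-module $D$ is projective. So restriction of cochains identifies $\HH^j(D,M)$ with the set of elements of $\HH^j(C,M)=\Hom_C(\Omega^j_C,M)$ which commute with $D$.
\end{proof}

Now let $U=U(\g)$ and let $e_1,\dots,e_n$ be a basis of $\g$. The elements $z_i=e_i^p-e_i^{[p]}$ generate the $p$-centre $Z_p$ of $U$. If $Z_p$ acts symmetrically on a $U$-bimodule $M$, then $M$ is a $G_1$-module under the adjoint action. Every $G_1$-module arises in this way, with trivial right action. Put
$$\mathbf C(M)=k[y_1,\dots,y_n]\ot C^\bullet(U,M),$$
with $\deg y_i=2$ and differential $\partial+\sum_iy_i\xi_{z_i}$. This complex is an exact functor of $M$.

\begin{lemma}\label{lem.complex}
The cohomology of $\mathbf C(M)$ is $H^\bullet(G_1,M)$.
\end{lemma}
\begin{proof}
Let $\bar E$ be the quotient of $U^e$ by the elements $z_i\ot1-1\ot z_i$. They form a regular sequence in $Z_p\ot Z_p$, and the bar resolution of $U$ is free over this ring. Apply the Shamash construction \cite[Thm.~7.2]{Eis} to the bar resolution and the homotopies above. It gives a free $\bar E$-resolution of $U$, and $\Hom_{\bar E}(-,M)$ turns this resolution into $\mathbf C(M)$.

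The map $x\mapsto x\ot1-1\ot x$ defines a homomorphism from the restricted enveloping algebra $u(\g)$ to $\bar E$. By the PBW theorem $\bar E$ is a free right $u(\g)$-module, and $\bar E\ot_{u(\g)}k=U$. Hence $\Ext^\bullet_{\bar E}(U,M)=\Ext^\bullet_{u(\g)}(k,M)$.
\end{proof}

Note that $\mathbf C(M)/(y_1,\dots,y_n)=C^\bullet(U,M)$ computes the ordinary Lie algebra cohomology $H^\bullet(\g,M)$.

\section{A vanishing theorem for the cotangent bundle of $G/P$}\label{s.nakano}
Let $P\supseteq B$ be a parabolic subgroup. We denote its Lie algebra by $\mf p$ and the Lie algebra of its unipotent radical by $\mf n$. We need two results about Frobenius splitting.
\begin{enumerate}[(F1)]
\item If $p$ is good, then $T^*(G/P)$ is Frobenius split \cite[Cor.~3]{KLT}.
\item If $Y$ is a smooth Frobenius split variety, not necessarily proper, with relative Frobenius $F$, then $F_*\Omega^\bullet_Y\cong\bigoplus_j\Omega^j_{Y^{(1)}}[-j]$ in the derived category of $Y^{(1)}$ \cite[Thm.~1.1]{Pe}.
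\end{enumerate}

\begin{theorem}\label{thm.nakano}
Assume that $p$ is good and put $X=T^*(G/P)$. Then $H^q(X,\Omega_X^j)=0$ whenever $q+j>\dim X$. In particular, $H^q(X,\mc O_X)=0$ for all $q>0$.
\end{theorem}
\begin{proof}
Every flag variety of $G$ is a flag variety of a basic group, so we may assume that $G$ is basic. Identify $\g$ with $\g^*$ by the form $\langle\,,\rangle$. Then $X=G\times^P\mf n$, and the moment map $\mu:X\to\g$ is projective, with image in $\mc N$. Let $\Sigma$ be the union of the supports of the sheaves $R^q\mu_*\Omega^j_X$ with $q+j>\dim X$. Suppose that $\Sigma\ne\emptyset$, and choose $e\in\Sigma$ whose orbit is open in $\Sigma$.

\emph{Step 1: the slice.} A cocharacter $\tau$ associated to $e$ defines a grading $\g=\bigoplus\g(i)$ with $e\in\g(2)$ and $\g_e\subseteq\bigoplus_{i\ge0}\g(i)$, see \cite[5.3, 5.8]{Jan2}. So $[\g,e]=\g_e^\perp$ has a graded complement $V\subseteq\bigoplus_{i\le0}\g(i)$. Put $\mc S=e+V$ and $Y=\mu^{-1}(\mc S)$. Let $\Gm$ act on $\g$ by $t\cdot x=t^2\Ad(\tau(t)^{-1})x$, and on $X$ by $t\cdot[g,x]=[\tau(t)^{-1}g,t^2x]$. This action contracts $\mc S$ to $e$. Since $\mu$ is proper, we get:
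\begin{itemize}
\item[$(*)$] every non-empty closed $\Gm$-stable subset of $\mc S$ contains $e$, and every non-empty closed $\Gm$-stable subset of $Y$ meets $\mu^{-1}(e)$.
\end{itemize}

Choose a smooth locally closed subvariety $J\subseteq G$ through $1$ whose tangent space at $1$ is a complement to $\g_e$. The action map $a:J\times\mc S\to\g$ is \'etale at $(1,e)$, and the base change of $X$ along $a$ is $J\times Y$. By $(*)$, $Y$ is smooth of pure dimension $s=\dim X-\dim Ge$.

Define $\Sigma_Y\subseteq\mc S$ like $\Sigma$, using the sheaves $R^q\mu_*\Omega_Y^j$ with $q+j>s$. Near $(1,e)$ we have
$$a^*R^q\mu_*\Omega^j_X=\bigoplus_b\Omega_J^b\boxtimes R^q\mu_*\Omega_Y^{j-b},$$
and hence $a^{-1}(\Sigma)=J\times\Sigma_Y$. Since $\Sigma$ has dimension $\dim J$ at $e$, the point $e$ is isolated in $\Sigma_Y$. So $\Sigma_Y=\{e\}$ by $(*)$.

\emph{Step 2: $Y$ is symplectic and Frobenius split.} Let $\omega$ be the symplectic form of $X$ and let $y\in\mu^{-1}(e)$. By the defining property of the moment map, $T_yY$ is the $\omega$-orthogonal of the image of $V^\perp\subseteq\g$ in $T_yX$. The pull-back of $\omega$ to $V^\perp$ is $(v,w)\mapsto\pm\langle e,[v,w]\rangle$. This is non-degenerate, because $\g=V^\perp\oplus\g_e$. So $\omega|_Y$ is non-degenerate along $\mu^{-1}(e)$, and then everywhere by $(*)$.

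Choose an open neighbourhood $O$ of $(1,e)$ on which $a$ is \'etale. We may assume that $O\subseteq J\times\mc S'$, where $\mc S'=\{x\in\mc S\mid(1,x)\in O\}$. The variety $O\times_\g X$ is \'etale over $X$, so it is Frobenius split by (F1). Its retract $\mu^{-1}(\mc S')$ is then Frobenius split too. Thus evaluation at $1$,
$$\mu_*\mc Hom(F_*\mc O_Y,\mc O_{Y^{(1)}})\to\mu_*\mc O_{Y^{(1)}},$$
is surjective near $e$. By $(*)$ it is surjective everywhere. As $\mc S$ is affine, $Y$ is Frobenius split.

\emph{Step 3: weights.} We say that a form $\eta$ has weight $w$ if $t^*\eta=t^w\eta$. Then $k[\mc S]$ is generated by elements of positive weight, and $\omega$ has weight $2$. Let $h^m(w)$ be the dimension of the weight $w$ part of $\bigoplus_{q+j=m}H^q(Y,\Omega^j_Y)$. This sum is a finite graded $k[\mc S]$-module, so $h^m(w)$ is finite, and it is zero for $w\ll0$.

The conjugate spectral sequence of $Y$ is $\Gm$-equivariant, and it degenerates by (F2). The inverse Cartier isomorphism multiplies weights by $p$. So the weight $pw$ part of $H^m_{\rm dR}(Y)$ has dimension $h^m(w)$. The Hodge spectral sequence now gives
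$$h^m(w)\le h^m(pw)\qquad\text{for all }m\text{ and }w.$$
By iteration, no group $H^q(Y,\Omega_Y^j)$ has a negative weight. For $q+j>s$ these groups are finite dimensional by Step~1, so they also have no positive weight.

\emph{Step 4: conclusion.} By Step~1 we have $H^q(Y,\Omega_Y^j)\ne0$ for some $q,j$ with $q+j>s$. This group is supported at $e$, so $q\le\dim\mu^{-1}(e)$. The variety $X\times_\g X$ is the union of the conormal bundles of the finitely many $G$-orbits in $G/P\times G/P$, so it has dimension $\dim X$. Hence $\dim Ge+2\dim\mu^{-1}(e)\le\dim X$. It follows that $q\le s/2$ and $j>s/2$.

The form $\omega$ and its Pfaffian give isomorphisms $\Omega_Y^{s-j}\cong\bigwedge^{s-j}T_Y\cong\Omega_Y^j$, whose composite raises weights by $2j-s>0$. Since $H^q(Y,\Omega^j_Y)$ has weight $0$, the group $H^q(Y,\Omega_Y^{s-j})$ has a negative weight. This contradicts Step~3, so $\Sigma=\emptyset$. The last assertion follows because $\Omega_X^{\dim X}\cong\mc O_X$.
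\end{proof}

Assume now that $G$ is basic. For $E=\mf p$ or $E=\mf n$, put $X_E=G\times^PE$ and let $\pi:X_E\to\g$ be the natural map. Let $x_1,\dots,x_n$ be linear coordinates on $\g$. Let $K(X_E)$ be the complex $k[y_1,\dots,y_n]\ot\bigwedge^\bullet T_{X_E}$, with $\bigwedge^j$ in degree $-j$, whose differential is contraction with $\sum_iy_i\,d(\pi^*x_i)$. We write $\tg=X_{\mf p}$ and $K=K(\tg)$. Then $K=\bigoplus_{m\ge0}K_m$, where $K_m$ consists of the terms whose degree in $y$ and exterior degree add up to $m$.

\begin{proposition}\label{prop.koszul}
The hypercohomology $\mathbb H^q(\tg,K)$ is zero for all $q\ne0$.
\end{proposition}
\begin{proof}
We view $K(X_E)$ as the Koszul complex on $X_E\times\g$ of the section of $\Omega^1_{X_E}$ given at $(x,y)$ by $v\mapsto\langle d\pi_x(v),y\rangle$. The image of this section in the relative cotangent bundle of $X_E\to G/P$ is a regular section, with zero scheme $G\times^P(E\times E^\perp)$. So $K(X_E)$ is quasi-isomorphic to the Koszul complex on $G\times^P(E\times E^\perp)$ of the induced section of the pull-back of $\Omega^1_{G/P}$. Its value at $[1,x,y]$ is the linear form $v\mapsto\langle[v,x],y\rangle$ on $\g/\mf p$.

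This form changes only by a sign when $x$ and $y$ are exchanged, and $\mf p^\perp=\mf n$. So both choices of $E$ lead to the same complex $K'$ on $I=G\times^P(\mf p\times\mf n)$. Put $\mathbf K=R\Gamma(I,K')$. It is a complex of $k[\g\times\g]$-modules with finitely generated cohomology. For $X=X_{\mf n}$ we have $\bigwedge^jT_X\cong\Omega_X^{\dim X-j}$, so $H^q(X,\bigwedge^jT_X)=0$ for $q>j$ by Theorem~\ref{thm.nakano}. Therefore $\mathbf K$ has no cohomology in positive degrees.

Put $c=\dim G/P$. The variety $I$ has dimension $n+c$, and its canonical bundle is the pull-back of $\omega_{G/P}^{-1}$. The dual of $K'$ is $K'\ot\omega_{G/P}[-c]$. Grothendieck duality for the proper map $I\to\g\times\g$ gives
$$R\Hom(\mathbf K,k[\g\times\g])\cong\mathbf K[-n].$$
The cohomology of $\mathbf K$ is supported on $\{(x,y)\in\g\times\mc N\mid[x,y]=0\}$. This set has codimension $n$, because $\mc N$ has finitely many orbits and centralisers are smooth. So the left hand side has no cohomology in degrees $<n$. Hence $\mathbf K$ has none in negative degrees.
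\end{proof}

\section{The cohomology groups $H^i(G_1,U(\g))$}\label{s.U}
In this section $G$ is basic, and we identify $Z_p$ with $k[\g^{(1)}]$. Choose $\rho\in X(T)$ with $\langle\rho,\alpha^\vee\rangle=1$ for all simple $\alpha$, and let the Weyl groups act on $\mf t^*$ by the dot action. For a standard Levi subgroup $L$ with Lie algebra $\mf l$ and Weyl group $W_L$, put $R_L=U(\mf l)^L$ and $Z_L=Z_p(\mf l)^L$. Put $R=R_G$. We recall Veldkamp's theorem and related facts from \cite[1.4--1.6]{T2}.
\begin{enumerate}[(V1)]
\item We have $\gr R_L=S(\mf l)^L$, and the Harish-Chandra map identifies $\Spec R_L$ with $\mf t^*/W_L$.
\item The centre of $U(\mf l)$ is $Z_p(\mf l)\ot_{Z_L}R_L$. It is free of rank $p^{\dim T}$ over $Z_p(\mf l)$.
\item The map $\Spec R_L\to\Spec Z_L$ is induced by the Artin--Schreier map $\mf t^*\to\mf t^{*(1)}$, which is \'etale and $W_L$-equivariant.
\end{enumerate}

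Fix a maximal ideal of $R$. Since $p$ is good, it is the image of a point $\lambda\in\mf t^*$ such that the roots with $(\lambda+\rho)(h_\alpha)=0$ are those of a standard Levi subgroup $L$. The stabiliser of $\lambda$ in $W$ is then $W_L$, by \cite[Thm.~3.14]{St}. Let $P\supseteq B$ be the parabolic subgroup with Levi factor $L$, and let $N_P$ be its unipotent radical.

Following \cite[Sect.~1]{BMR2}, let $\mc D$ be the sheaf on $G/P$ of $L$-invariant crystalline differential operators on the $L$-torsor $G/N_P$. Its construction needs no assumption on $p$. Over an open set $O$ on which the torsor is trivial, it is $\mc D_O\ot U(\mf l)$. Here $\mc D_O$ is the sheaf of crystalline differential operators on $O$, which is an Azumaya algebra over $T^*O^{(1)}$ \cite[Thm.~2.2.3]{BMR1}. The order filtration has $\gr\mc D=\mc O_{\tg}$. The actions of $G$ and $L$ give homomorphisms from $U$ and $R_L$ to $\Gamma(\mc D)$. They agree on $R$, and the second one is central. Finally, the map $v\mapsto v^p-v^{[p]}$ on invariant vector fields embeds $\mc O_{\tg^{(1)}}$ in the centre of $\mc D$, compatibly with $Z_p\subseteq U$.

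The results of \cite{BMR1,BMR2} come with restrictions on $p$, so we prove the two facts about $\mc D$ that we need.

\begin{lemma}\label{lem.azumaya}
The image of $\lambda$ in $\Spec R_L$ has an affine open neighbourhood $\Spec R'$ with the following properties.
\begin{enumerate}[{\rm(i)}]
\item $R'$ is \'etale over $R$ and over $Z_L$.
\item $\mc D'=\mc D\ot_{R_L}R'$ is an Azumaya algebra on $\mc Z=\tg^{(1)}\times_{\Spec Z_L}\Spec R'$.
\item $H^0(\mc Z,\mc D')=U\ot_RR'$, and $H^q(\mc Z,\mc D')=0$ for $q>0$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) The stabiliser of $\lambda$ is $W_L$. By (V1) and (V3), the completed local rings of all three algebras are identified with the $W_L$-invariants in the completed local ring of $\mf t^*$ at $\lambda$. So (i) holds for every small enough neighbourhood.

(ii) It suffices to arrange that $A=U(\mf l)\ot_{R_L}R'$ is Azumaya over its centre $C$. By (V2) and (i), $C$ is \'etale over $Z_p(\mf l)$. As $A$ is flat over $Z_p(\mf l)$, it is locally free over $C$, of rank $p^{\dim L-\dim T}$.

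The form $\lambda+\rho$ extends to an $L$-invariant character of $\mf l$. The tensor product of this character with the Steinberg module of highest weight $(p-1)\rho$ is a simple $A$-module of dimension $p^{(\dim L-\dim T)/2}$. So $A$ is Azumaya at the corresponding point of $\Spec C$. This point is fixed by $L$ and lies over $\lambda$. It is therefore the unique closed orbit in its fibre of the quotient map $\Spec C\to\Spec R'$. The non-Azumaya locus is closed and $L$-stable, so its image in $\Spec R'$ is closed and does not contain $\lambda$. Now shrink $\Spec R'$.

(iii) We claim that the natural map
\begin{equation}\label{eq.sections}
k[\g]\ot_{k[\g]^G}k[\mf l]^L\to R\Gamma(\tg,\mc O)
\end{equation}
is a quasi-isomorphism. The map $\tg\to\Spec k[\mf l]^L$ is flat, with zero fibre $G\times^P(\mc N_L+\mf n)$. We have $R\Gamma(T^*(G/B),\mc O)=k[\mc N]$, by Theorem~\ref{thm.nakano} and the normality of $\mc N$, and the same holds for $L$. The statement for $L$ shows that the derived direct image of the structure sheaf under $T^*(G/B)\to G\times^P(\mc N_L+\mf n)$ is the structure sheaf. The statement for $G$ then shows that the zero fibre has cohomology $k[\mc N]$, in degree $0$. So \eqref{eq.sections} becomes a quasi-isomorphism after applying $-\ot^L_{k[\mf l]^L}k$. The claim follows from the graded Nakayama lemma.

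The ring $k[\mf l]^L$ is graded free over $k[\g]^G$, since it is finite over it and both are polynomial rings. By \eqref{eq.sections} and (V1), the order filtration now gives $R\Gamma(G/P,\mc D)=U\ot_RR_L$. Localising yields (iii).
\end{proof}

We put $U'=U\ot_RR'$.

\begin{lemma}\label{lem.restriction}
Let $V\subseteq\mc Z$ be an affine open set, and put $C=k[V]$ and $D=\Gamma(V,\mc D')$. If $M$ is a $D$-bimodule on which $C$ acts symmetrically, then restriction $\HH^\bullet(D,M)\to\HH^\bullet(U,M)$ is an isomorphism.
\end{lemma}
\begin{proof}
Put $Q=D\ot_U^LD$. Then $\HH^\bullet(U,M)=\Ext^\bullet_{D^e}(Q,M)$, and restriction is induced by the multiplication $Q\to D$. The object $Q$ is represented by the Chevalley--Eilenberg complex $D\ot\bigwedge^\bullet\g\ot D$. This is a complex of length $n$ of finite projective modules over the regular ring $C\ot C$, which has dimension $2n$. Its homology is supported on $V\times_{\g^{(1)}}V$, which is \'etale over $(\tg\times_\g\tg)^{(1)}$.

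The variety $\tg\times_\g\tg$ is a finite union of vector bundles $G\times^{P\cap P'}(\mf p\cap\mf p')$, with $P'\supseteq T$ conjugate to $P$. Each is irreducible of dimension $n$, and each contains points over regular semisimple elements. Let $f\in Z_p$ be the discriminant, whose non-zero locus is the regular semisimple set. Then $V\times_{\g^{(1)}}V$ has pure dimension $n$, and $f$ vanishes on none of its components.

By the acyclicity lemma, a complex of finite projective modules over a regular ring is a resolution if its length is at most the codimension of the support of its homology. So $Q=D\ot_UD$, and this module has projective dimension at most $n$. Its associated primes are therefore generic points of $V\times_{\g^{(1)}}V$. In particular, $f$ is not a zero divisor on $Q$.

Since $R'$ is \'etale over $R$, we have $R'\ot_RR'=R'\times R''$, the first projection being multiplication. Accordingly $Q=Q'\oplus Q''$ with $Q'=D\ot_{U'}D$. A lift to $R'\ot R'$ of the idempotent $(1,0)$ is central in $D^e$. It acts as $0$ on $Q''$ and as $1$ on $M$. So $\Ext^\bullet_{D^e}(Q'',M)=0$.

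It remains to show that the surjection $Q'\to D$ is injective, and we may invert $f$ to do so. The map $\tg\to\g$ is finite over the regular semisimple set, so the open set $\mc Z_f$ is affine. By Lemma~\ref{lem.azumaya}(iii) we have $\Gamma(\mc Z_f,\mc D')=U'_f$. Hence $D_f=U'_f\ot_{k[\mc Z_f]}k[V_f]$, where $V_f$ is open in $\mc Z_f$. It follows that $D_f\ot_{U'_f}D_f=D_f$.
\end{proof}

\begin{theorem}\label{thm.U}
We have $H^i(G_1,U)=0$ for all odd $i$. With $\lambda$, $P$ and $R'$ as above, and for all $m\ge0$,
$$H^{2m}(G_1,U)\ot_RR'\cong\mathbb H^0(\tg,K_m)^{(1)}\ot_{Z_L}R'.$$
\end{theorem}
\begin{proof}
Let $V$ and $D$ be as in Lemma~\ref{lem.restriction}. Lemmas~\ref{lem.hkr} and~\ref{lem.restriction} give isomorphisms
\begin{equation}\label{eq.polyvector}
\textstyle\HH^j(U,D)\cong\HH^j(D,D)\cong\Gamma(V,\bigwedge^jT_{\mc Z}),
\end{equation}
under which $\xi_{z_i}$ becomes contraction with $dz_i$. They are compatible with restriction to a smaller affine open set $V_1$. Indeed, both lemmas also apply to the $D$-bimodule $D_1=\Gamma(V_1,\mc D')$, and the maps $\HH^j(D,D)\to\HH^j(D,D_1)\leftarrow\HH^j(D_1,D_1)$ commute with the operators $\xi_c$, $c\in k[V]$.

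Choose a finite affine open cover of $\mc Z$. By Lemma~\ref{lem.azumaya}(iii), the \v Cech complex $\check C$ of $\mc D'$ is a finite resolution of $U'$ by $U$-bimodules on which $Z_p$ acts symmetrically. By Lemma~\ref{lem.complex}, the total complex of $\mathbf C(\check C)$ computes $H^\bullet(G_1,U')=H^\bullet(G_1,U)\ot_RR'$.

Let $k[y]_a$ be the space of homogeneous polynomials of degree $a$ in the $y_i$, and let $\tau_{\le}$ denote canonical truncation. For a bimodule $M$ put
$$F_m\mathbf C(M)=\bigoplus_{a\ge0}k[y]_a\ot\tau_{\le m-a}C^\bullet(U,M).$$
This is a subcomplex, because $\xi_{z_i}$ maps $\tau_{\le j}$ into $\tau_{\le j-1}$. The filtration is finite in each degree. There is a natural quasi-isomorphism from $F_m/F_{m-1}$ to the complex $\bigoplus_{a+j=m}k[y]_a\ot\HH^j(U,M)$ with differential $\sum y_i\xi_{z_i}$. The term indexed by $(a,j)$ has degree $2a+j=2m-j$.

Now $\mc Z$ is \'etale over $\tg^{(1)}$, and the $z_i$ are linear coordinates on $\g^{(1)}$. So by \eqref{eq.polyvector}, the $m$-th graded piece of $\mathbf C(\check C)$ is quasi-isomorphic to the \v Cech complex of the pull-back of $K_m^{(1)}[-2m]$ to $\mc Z$. By flat base change, its cohomology in degree $i$ is
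$$\mathbb H^{i-2m}(\tg,K_m)^{(1)}\ot_{Z_L}R'.$$
By Proposition~\ref{prop.koszul} this is zero unless $i=2m$. This gives the stated isomorphism, and it shows that $H^i(G_1,U)\ot_RR'=0$ for odd $i$. The ring $R'$ is flat over $R$ and has a point over the chosen maximal ideal, which was arbitrary. Hence $H^i(G_1,U)=0$ for odd $i$.
\end{proof}

\section{The cohomology groups $H^i(G_1,k[\g])$}\label{s.g}
We return to an arbitrary connected reductive group $G$. The next lemma is needed for the necessity of our condition on $p$.

\begin{lemma}\label{lem.centre}
If $X(T)/\Z\Phi$ has $p$-torsion, then $H^i(G_1,k[\g])\ne0$ for some odd $i$.
\end{lemma}
\begin{proof}
Choose a direct summand $\Z/q$ of $X(T)/\Z\Phi$, with $q>1$ a power of $p$. The projection onto it defines a central subgroup $\mu_q\subseteq T$. Put $\hat G=(G\times\Gm)/\mu_q$, with $\mu_q$ embedded antidiagonally, and let $\hat T$ be the image of $T\times\Gm$. The character $\chi=(0,q)$ of $\hat G$ is smooth and has kernel $G$. So $\g$ is the kernel of the invariant linear form $\ell=d\chi$ on $\hg$.

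If $\nu\in X(T)$ represents the element $q/p$ of the summand $\Z/q$, then
$$\chi=p\,(\nu,q/p)-(p\nu,0)\in pX(\hat T)+\Z\Phi.$$
So $\ell$ vanishes on the central subalgebra $\mf z=\bigcap_\alpha\ker d\alpha$ of $\Lie\hat T$. Put $M=k[\hg]\ot\chi$.

\emph{Claim 1: $\ell$ acts nilpotently on each $H^i(\hat G_1,M)$.} Let $(e_a)$ be a basis of $\hg$, with dual basis $(x_a)$. On the Chevalley--Eilenberg complex $\bigwedge^\bullet\hg^*\ot M$, consider the operator $\sum_ax_a\iota(e_a)$, where $\iota$ denotes contraction. Its graded commutator with the differential obeys the Leibniz rule. By Cartan's formula, this commutator is zero on $k[\hg]$, because $[x,x]=0$. It is zero on $\hg^*$, because $[x,v]+[v,x]=0$. It multiplies the generator of $\chi$ by $\ell$. So $\ell$ annihilates $H^\bullet(\hg,M)$. The claim follows by filtering $\mathbf C(M)$ by the degree in $y$.

\emph{Claim 2: $H^\bullet(\hat G_1,M)\ne0$.} If $\mathbf C(M)$ were acyclic, then so would be $\mathbf C(M)/(y)$, and $H^\bullet(\hg,M)$ would vanish. As $\hg$ is unimodular, its top cohomology group is the space of coinvariants of $M$. So it suffices to show that this space is non-zero.

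Let $e$ be a sum of non-zero root vectors, one for each simple root, and let $\Gamma$ be its stabiliser in $\hat G_1$. Restriction of functions to the $\hat G_1$-orbit of $e$ maps $M$ onto $\ind_\Gamma^{\hat G_1}\chi$. By \cite[I.8.17]{Jan}, this module is isomorphic to $u(\hg)\ot_{u(\hg_e)}\theta$ for some restricted character $\theta$ of $\hg_e$. The algebra $\hg_e$ is graded by height, and its component of degree zero is $\mf z$. Homogeneous elements of non-zero degree are $p$-nilpotent, so $\theta$ vanishes on them. It also vanishes on $\mf z$, since $\mf z$ is central and acts trivially on $M$. So $\theta=0$, and $M$ has a non-zero trivial quotient. This proves the claim.

By the two claims, there is an $i$ such that $\ell$ has non-zero kernel and non-zero cokernel on $H^i(\hat G_1,M)$. The exact sequence
$$0\to M\xrightarrow{\ \ell\ }M\to k[\g]\ot\chi\to0$$
shows that $H^j(\hat G_1,k[\g]\ot\chi)\ne0$ for both $j=i-1$ and $j=i$. Since $\hat G_1/G_1\cong\mu_p$, this group is a weight space of $H^j(G_1,k[\g])$.
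\end{proof}

\begin{theorem}\label{thm.main}
We have $H^i(G_1,k[\g])=0$ for all odd $i$ if and only if $p$ is pretty good for $G$. In particular, this vanishing holds under {\rm(H1)--(H3)}.
\end{theorem}
\begin{proof}
Assume that $p$ is pretty good. By Lemma~\ref{lem.basic} we may take $G$ basic. Then $k[\g]\cong S(\g)$ by (H3). Moreover $S(\g)\cong U$ as $G$-modules, by a theorem of Friedlander and Parshall \cite{FP2}; see \cite[1.4]{T2} for a proof under (H1)--(H3). So the vanishing follows from Theorem~\ref{thm.U}.

Now assume that $p$ is not pretty good. If $p$ is bad, then some $\Z\Phi/\Z\Psi$ has $p$-torsion. So by Section~\ref{ss.hyp} we are in one of the following two cases.

\emph{Case 1: $Y(T)/\Z\Phi^\vee$ has $p$-torsion.} Then the $h_\alpha$, $\alpha$ simple, are linearly dependent. Write $G=\hat G/S$, where $S$ is a central torus and $\hat G$ is connected reductive with simply connected derived group. The corresponding elements $h_\alpha$ of $\hg$ are independent and lie in $[\hg,\hg]$. So $\mf s=\Lie S$ meets $[\hg,\hg]$ non-trivially. In the exact sequence of $G$-modules
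$$0\to\g^*\to\hg^*\to\mf s^*\to0,$$
the $G_1$-invariants of $\hg^*$ vanish on $[\hg,\hg]$, so they do not map onto $\mf s^*$. Hence $H^1(G_1,\g^*)\ne0$, and $\g^*$ is a direct summand of $k[\g]$.

\emph{Case 2: $X(T)/\Z\Psi$ has $p$-torsion for some $\Psi\subseteq\Phi$.} Take a general element $s$ of $\bigcap_{\alpha\in\Psi}\ker d\alpha\subseteq\mf t$. Its connected centraliser $H$ is reductive with Lie algebra $\mf h=\g_s$, see \cite[9.1, 13.19]{Bo}. The root system of $H$ is $\Psi'=\Phi\cap(\Z\Psi+pX(T))$. The lattices $\Z\Psi\subseteq\Z\Psi'$ have the same image in $X(T)/pX(T)$, and the dimension of this image is less than the rank of $\Z\Psi$. So $X(T)/\Z\Psi'$ has $p$-torsion.

By Lemma~\ref{lem.centre}, $H^i(H_1,k[\mf h])\ne0$ for some odd $i$. The support of this module is closed, and stable under scalars and under translation by the $H$-fixed element $s$. So it contains $0$, and then also $s$. Since $\g=\mf h\oplus[\g,s]$, the map $G\times^H\mf h\to\g$ is \'etale at $[1,s]$. Lemma~\ref{lem.slice} now gives $H^i(G_1,k[\g])\ne0$.
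\end{proof}

Taking the homogeneous components of $k[\g]$, we obtain the following.

\begin{corollary}
If $p$ is pretty good for $G$, then $H^i(G_1,S^m(\g^*))=0$ for all odd $i$ and all $m\ge0$. In particular, $H^\bullet(G_1,k)$ is concentrated in even degrees.
\end{corollary}

\section{The cohomology groups $H^i(G_1,k[G])$}\label{s.G}
In \cite[Sect.~3]{T1} the group $G$ is assumed to be a central quotient of a basic group. For such a group $p$ is good and $X(T)/\Z\Phi$ has no $p$-torsion, so the next theorem applies to it.

\begin{theorem}\label{thm.G}
Assume that $p$ is good for $G$ and that $X(T)/\Z\Phi$ has no $p$-torsion. Then $H^i(G_1,k[G])=0$ for all odd $i$.
\end{theorem}
\begin{proof}
Write $G=\hat G/S$ as in Case~1 above. Since $X(S)$ is torsion-free, $p$ is pretty good for $\hat G$. We have $H^i(G_1,k[G])=H^i(\hat G_1,k[G])$, and $k[G]=k[\hat G]^S$ is a direct summand of $k[\hat G]$. So we may replace $G$ by $\hat G$. In the same way we may then replace it by the group $G'$ of Lemma~\ref{lem.basic}. Thus we assume that $G$ has a separable isogeny onto a basic group.

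Now $G$ has a representation $\sigma:G\to\GL(E)$ such that $d\sigma$ embeds $\g$ as a $G$-module direct summand of $\mf{gl}(E)$, see \cite[1.4]{T2}. Following \cite{BR}, we project $\sigma(g)-1$ to $\g$. This gives an equivariant morphism $\phi:G\to\g$ with $\phi(1)=0$ and $d\phi_1={\rm id}$.

Let $i$ be odd. The support of $H^i(G_1,k[G])$ is closed and stable under conjugation, so it suffices to show that it contains no $s\in T$. Let $H$ be the connected centraliser of $s$. It is reductive, $p$ is pretty good for it, and $\g=\mf h\oplus(\Ad(s)-1)\g$. So the conjugation map $G\times^HH\to G$ is \'etale at $[1,s]$. If ${\rm pr}:\g\to\mf h$ is the projection, then $h\mapsto{\rm pr}\,\phi(s^{-1}h)$ is an $H$-equivariant morphism $H\to\mf h$ which is \'etale at $s$. By Theorem~\ref{thm.main} we have $H^i(H_1,k[\mf h])=0$. Two applications of Lemma~\ref{lem.slice} finish the proof.
\end{proof}

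\begin{remark}
In contrast with Theorem~\ref{thm.main}, we have not determined the exact set of primes for which the conclusion of Theorem~\ref{thm.G} holds. It can be larger than the set of pretty good primes, since the theorem covers ${\rm PGL}_m$ for all $p$.
\end{remark}

\section{The cohomology groups for Borel subgroups and for the higher Frobenius kernels}\label{s.counter}
By \cite{T1}, the groups $H^1(B_r,k[\mf b])$ and $H^1(G_r,k[\g])$ vanish for all $r$ under (H1)--(H3). We show that neither statement extends to all odd degrees. In this section $N$ is the unipotent radical of $B$, and $\mf b$ and $\mf n$ are the Lie algebras of $B$ and $N$.

\begin{proposition}
If $G=\GL_{12}$ and $p\ge3$, then $H^i(B_1,k[\mf b])\ne0$ for some odd $i$.
\end{proposition}
\begin{proof}
Put $\mc H^\bullet=H^\bullet(B_1,k[\mf b])=H^\bullet(N_1,k[\mf b])^{T_1}$. We give it an internal grading by the sum of the polynomial degree and the height of the $T$-weight. The normalised Hochschild complex of the $N_1$-module $k[\mf b]$ is finite dimensional in each internal degree. With $t$ recording the polynomial degree, its Euler characteristic is
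$$\frac{{\rm ch}\,k[\mf b]}{{\rm ch}\,k[N_1]}=\frac1{(1-t)^{\dim T}}\prod_{\alpha>0}\frac{1-e^\alpha}{(1-te^\alpha)(1-e^{p\alpha})}.$$
To get the Euler characteristic of $\mc H^\bullet$ in the internal grading, substitute $\zeta(\alpha)t^{{\rm ht}\,\alpha}$ for $e^\alpha$ and average over the complex characters $\zeta$ of $X(T)/pX(T)$. Each factor $(1-e^\alpha)/(1-te^\alpha)$ becomes regular at $t=1$. So the result has a pole of order at most $\dim\mf b=78$ at $t=1$.

Suppose that the odd cohomology vanishes. Then this Euler characteristic is the Hilbert series of $\mc H^\bullet$. The classes $y_i$ of Lemma~\ref{lem.complex}, which holds for any restricted Lie algebra, give a graded homomorphism $k[\mf b\times\mf n]^{(1)}\to\mc H^{\bullet}$. Its image must have Krull dimension at most $78$.

Let $(x,y)\in\mf b\times\mf n$ with $[x,y]=0$, $y\ne0$ and $y^{[p]}=0$. Then $ky$ is the Lie algebra of a subgroup $\alpha_p\subseteq N_1$ which fixes $x$. Restriction to this subgroup and evaluation at $x$ give a ring homomorphism $\mc H^\bullet\to H^\bullet(\alpha_p,k)$. It sends a function $f$ of degree $a$ in the second variable to $f(x,y)c^a$, where $c\in H^2(\alpha_p,k)$ is not nilpotent. So the kernel of our homomorphism vanishes at all such pairs.

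Take $x$ and $y$ in the nilradical of the parabolic subalgebra with three blocks of size $4$. This nilradical has dimension $48$, its derived algebra has dimension $16$, and its elements satisfy $y^3=0$. Its commuting variety has dimension at least $2\cdot48-16=80$. This is a contradiction.
\end{proof}

\begin{proposition}
If $G=\GL_2$ and $r\ge2$, then $H^3(B_r,k[\mf b])$ and $H^3(G_r,k[\g])$ are both non-zero.
\end{proposition}
\begin{proof}
Write $k[\mf b]=k[a,h,v]$, where $a$ is a diagonal entry, $h$ is the difference of the diagonal entries and $v$ is the off-diagonal entry. The group $N\cong\mathbb G_a$ fixes $a$ and $h$, and acts by $v\mapsto v+uh$. Let $A$ be the localisation of $k[a,h,v^{p^r}]$ at the prime ideal $(h)$. Let $C$ be the complex of $T_r$-invariants in the Hochschild complex of the $N_r$-module $k[\mf b]$, localised at this prime. It is a complex of finite free modules over the discrete valuation ring $A$.

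The $N_r$-module $k[\mf b][h^{-1}]$ is injective, so $H^i(C)$ is a torsion module for $i>0$. Let $m_i$ be its minimal number of generators. Modulo $h$ the group $N$ acts trivially, so $H^i(C/hC)$ has dimension $\dim H^i(N_r,k)$ over $A/hA$. This dimension is $r$ for $i=1$ and $r(r+1)/2$ for $i=2$, see \cite[I.4.27]{Jan}. The universal coefficient theorem gives
$$m_1+m_2=r,\qquad m_2+m_3=r(r+1)/2.$$
Hence $m_3>0$, and the support of $H^3(B_r,k[\mf b])$ contains the divisor $h=0$.

Put $V=\{(x,t)\in\g\times k\mid\det(x-t)=0\}$. The natural map $G\times^B\mf b\to V$ is an isomorphism over the non-scalar matrices, and the divisor $h=0$ contains such matrices. So $H^3(G_r,k[V])\ne0$ by Lemma~\ref{lem.slice}. Finally, $k[V]\cong k[\g]\oplus k[\g]$ as a $G$-module.
\end{proof}

\end{document}
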